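\documentclass[a4paper,10pt]{amsart}

\usepackage{amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\fix}{\operatorname{Fix}}
\newcommand{\crit}{\operatorname{Crit}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

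\begin{document}

\title[Torsion and periodic orbits of composite period]{Torsion for action functionals with cyclic symmetry and periodic orbits of composite period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every dimension, that a strongly non-degenerate Hamiltonian diffeomorphism of a torus has simple periodic orbits of every sufficiently large odd period, provided that a signed sum of Floquet multipliers at its fixed points is not zero. The known proofs of the Conley conjecture produce prime periods. We keep the $\Z_k$-symmetry of the discrete action functional at the chain level and compute Reidemeister torsion in the faithful isotypical components. Orbits whose period is a proper divisor of $k$, about which nothing is known, are then eliminated with Dirichlet characters. Degenerate maps are covered if periods are understood in the virtual sense, and so are asymptotically linear systems and systems of pendulum type. As an application, the set of periods has positive density for every strongly non-degenerate Hamiltonian diffeomorphism of a torus with simple Floquet spectrum.
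\end{abstract}

\setcounter{tocdepth}{2}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

This paper is about the set of periods of a Hamiltonian diffeomorphism. On a symplectic torus, such a map has a simple periodic orbit of every large prime period as soon as its contractible fixed points are isolated. This statement, the Conley conjecture, was proved under non-degeneracy assumptions by Conley--Zehnder~\cite{CZ2} and Salamon--Zehnder~\cite{SZ}, for standard tori by Hingston~\cite{Hi}, and for all closed symplectically aspherical manifolds by Ginzburg~\cite{Gi}. On surfaces much more is true. By Franks and Handel~\cite{FH}, a non-trivial Hamiltonian diffeomorphism of a closed surface of positive genus has an iterate with orbits of \emph{all} large periods. Whether anything of this kind holds in higher dimensions has, as far as we know, remained open. The global results known to us, including the recent ones of~\cite{BSWX}, find periods that are primes, prime powers or, as in~\cite{Ke}, products of two primes. These form a set of density zero.

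The obstacle is easy to describe. If $k$ is prime, a $k$-periodic orbit is either simple or the iterate of a fixed point, and the fixed points are finitely many and independent of $k$. If $k$ is composite, there are also iterates of orbits whose period is a proper divisor of $k$. One knows nothing about their number, actions or indices, and they could account for all of Floer homology. Smith theory does not help: by Oliver~\cite{Ol}, when $k$ is not a prime power, every finite complex of Euler characteristic one is the fixed point set of a $\Z_k$-action on a finite contractible complex.

Composite periods can be reached under additional hypotheses. A non-linear twist at an elliptic point gives Birkhoff--Lewis orbits~\cite{Mo}, a transverse homoclinic point gives a horseshoe, and convexity gives the subharmonics of Ekeland and Hofer~\cite{EH}. We assume none of these. Our hypothesis involves only the fixed point indices and the linearizations at the fixed points.

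The approach comes from Hein, Hryniewicz and Macarini~\cite{HHM}. They let $\Z_k$ act on chain complexes of the discrete action functional, instead of passing to the Borel construction. They study the trivial isotypical component and point out that the others carry new information. We use the components of the \emph{faithful} characters. If there is no simple $k$-periodic orbit then these components are acyclic, but they have a Reidemeister torsion, which only a chain level construction can see. The $k$-th iterate of a fixed point contributes a product of numbers $|1-\zeta|$, with $\zeta$ a primitive $k$-th root of unity, and the exponents record its Floquet multipliers. An orbit of intermediate period contributes a quantity which we cannot compute, but which depends only on the restriction of the character to a proper subgroup. Summing against a primitive Dirichlet character removes all these unknown terms at once. We use the functional and the point of view of~\cite{HHM}, while their transversality theorem is replaced by equivariant triangulations.

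The use of torsion and of $L(1,\eta)\neq0$ to recover the weights of a cyclic action goes back to Franz~\cite{Fr} and de Rham; see~\cite[\S12]{Mi} and~\cite{Ro}. Torsion appears in Floer theory, for other purposes, in~\cite{Lee}. Floquet multipliers counted with their Krein signatures are used in~\cite{GG} to study pseudo-rotations.

We do not solve the problem in full. Even periods, and maps for which our invariant vanishes, are left open; see Section~\ref{sssec_open}. \\

\noindent {\it Organization of the paper.} The rest of this section contains the statements and an example. Section~\ref{sec_torsion} develops torsion for invariant functions and involves no dynamics. Section~\ref{sec_action} relates the discrete action functional to Floquet multipliers. The main results are proved in Section~\ref{sec_proofs}, using an estimate on character sums which is postponed to Appendix~\ref{app_sums}.

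\subsection{Main results}

We describe the class of systems in Section~\ref{sssec_setting} and the invariant in Section~\ref{sssec_traces}. The Period Theorem is stated in Section~\ref{sssec_period}, and its applications in Sections~\ref{sssec_appl} and~\ref{sssec_example}.

\subsubsection{Hamiltonians and periods}\label{sssec_setting}

Equip $\R^{2n}$ with $\omega_0=\sum dx_j\wedge dy_j$, and define Hamiltonian vector fields by $i_{X_H}\omega_0=dH$. Let $\Gamma\subset\R^{2n}$ be a discrete subgroup with linear span $V$, and set $M=\R^{2n}/\Gamma$. We consider smooth $1$-periodic Hamiltonians $H_t=Q_t+R_t$ on $\R^{2n}$ such that
\begin{itemize}
\item[(H1)] $Q_t$ is a quadratic form invariant under translations by $V$, and $R_t$ is $\Gamma$-invariant with bounded first and second derivatives;
\item[(H2)] the time-one map $P$ of $Q_t$ satisfies $\ker(P-I)=V$.
\end{itemize}
An integer $k\geq1$ is {\it admissible} if $\ker(P^k-I)=V$. There are three basic cases.
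\begin{itemize}
\item If $\Gamma$ is a lattice and $Q=0$ we get all Hamiltonian diffeomorphisms of a torus with a constant symplectic form. Every $k$ is admissible.
\item If $\Gamma=0$ we get asymptotically linear systems on $\R^{2n}$.
\item If $\Gamma=\Z^n\times0$ and $H=\frac12|y|^2+U(t,x)$ we get systems of pendulum type. Every $k$ is admissible.
\end{itemize}

Let $\tilde\varphi$ be the time-one map of $H$ on $\R^{2n}$ and $\varphi$ the induced map of $M$. A periodic point of $\varphi$ is {\it contractible} if it is the image of a periodic point of $\tilde\varphi$. The two minimal periods then agree, because $\Gamma$ has no torsion. We call $\varphi$ {\it strongly non-degenerate} if, for every $k$, the matrix $d\varphi^k-I$ is invertible at all contractible fixed points of $\varphi^k$. The following notion is due to Chow, Mallet-Paret and Yorke~\cite{CMY}.

\begin{definition}
An integer $k$ is a {\it virtual period} of $\varphi$ if some tangent vector at a contractible periodic point has minimal period $k$ under $d\varphi:TM\to TM$.
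\end{definition}

The zero vector is allowed. If $\varphi$ is strongly non-degenerate then virtual periods are the same as minimal periods of contractible orbits.

\subsubsection{Definition of the Krein traces}\label{sssec_traces}

On $\C^{2n}$ consider the Krein form
\[
\kappa(x,y)=2\im\langle x,y\rangle,\qquad \langle x,y\rangle=\textstyle\sum_j \bar x_jy_j .
\]
For a real symplectic matrix $A$ and $|\lambda|=1$, this Hermitian form is non-degenerate on the generalized $\lambda$-eigenspace of $A$; see~\cite{Lo}. Denote its signature there by $\sigma_\lambda(A)$. Then $\sigma_{\bar\lambda}=-\sigma_\lambda$ and $\sum_\lambda|\sigma_\lambda|\leq2n$.

Assume that the set $\fix_0(\varphi)$ of contractible fixed points is finite, and let $i(\varphi,x)$ be the fixed point index. Put $i_\infty=\sign\det(I-P)$ if $\Gamma=0$, and $i_\infty=0$ otherwise.

\begin{definition}
The {\it total signature} of $\varphi$ at $\lambda\in S^1$ and the {\it $l$-th Krein trace} of $\varphi$ are
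\[
s_\lambda(\varphi)=\sum_{x\in\fix_0(\varphi)}i(\varphi,x)\,\sigma_\lambda(d\varphi(x))-i_\infty\,\sigma_\lambda(P),
\qquad
\K_l(\varphi)=\sum_{\lambda\in S^1}s_\lambda(\varphi)\im\lambda^l .
\]
\end{definition}

\begin{remark}\label{rmk_some_l}
Since $s_{\bar\lambda}=-s_\lambda$ we have $\sum_\lambda s_\lambda\lambda^{\pm l}=\pm\sqrt{-1}\,\K_l$. By Vandermonde's determinant, $\K_l\neq0$ for some $l\geq1$ if and only if $s_\lambda\neq0$ for some $\lambda$.
\end{remark}

\subsubsection{The Period Theorem}\label{sssec_period}

Let $\delta(k)$ be the number of divisors of $k$.

\begin{theorem}[Period Theorem]\label{main1}
Assume that $\fix_0(\varphi)$ is finite, and set
\[
v=2n\Big(|i_\infty|+\sum_{x\in\fix_0(\varphi)}|i(\varphi,x)|\Big).
\]
Let $l\geq1$, and let $k$ be an admissible integer coprime to $2l$ such that
\begin{equation}\label{threshold}
|\K_l(\varphi)|>4\pi l^2v\ \frac{\delta(k)^3(1+\log k)}{k}.
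\end{equation}
Then $k$ is a virtual period of $\varphi$. If moreover the contractible fixed points of $\varphi^k$ are non-degenerate, then $\varphi$ has at least two contractible periodic orbits of minimal period $k$.
\end{theorem}

Since $\delta(k)=O(k^\epsilon)$ for every $\epsilon>0$, inequality~\eqref{threshold} holds for all large $k$ whenever $\K_l(\varphi)\neq0$. Taking $l=1$ we obtain

\begin{corollary}
A strongly non-degenerate Hamiltonian diffeomorphism of a torus with $\K_1\neq0$ has at least two simple contractible periodic orbits of every sufficiently large odd period.
\end{corollary}

\begin{remark}
The threshold~\eqref{threshold} does not involve higher derivatives of $\varphi$, nor the distance between its fixed points. If a non-degenerate fixed point has a simple non-real multiplier on the unit circle, then a $C^\infty$-small perturbation moves this multiplier and its conjugate and no others. For such maps $\K_1=0$ is therefore an exceptional coincidence.
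\end{remark}

\subsubsection{Density of periods, and even Hamiltonians}\label{sssec_appl}

We say that $\varphi$ has {\it simple Floquet spectrum} if each multiplier on the unit circle of a simple contractible periodic orbit is a simple eigenvalue, and is not a multiplier of another such orbit of the same period.

\begin{theorem}\label{main2}
Let $\varphi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a torus. The set of minimal periods of its contractible orbits has positive lower density in each of the following cases:
\begin{itemize}
\item[(i)] $s_\lambda(\varphi^m)\neq0$ for some $m\geq1$ and some $\lambda\in S^1$;
\item[(ii)] all contractible periodic orbits are hyperbolic.
\end{itemize}
One of these holds whenever $\varphi$ has simple Floquet spectrum.
\end{theorem}

Case (ii) follows from the classical index argument of~\cite{CZ2}; the new case is (i). In the next statement only the linearizations at explicitly known equilibria enter the spectral hypothesis.

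\begin{corollary}\label{cor_even}
Assume that $H_t(-z)=H_t(z)$ and that $\fix_0(\varphi)$ is finite. Consider the matrices $d\varphi(p)$ for $p\in\frac12\Gamma/\Gamma$, together with $P$ if $\Gamma=0$. Suppose that the algebraic multiplicities of some $\lambda\in S^1$ in these matrices add up to an odd number. Then there is $l\geq1$ such that every sufficiently large admissible integer coprime to $2l$ is a virtual period of $\varphi$.
\end{corollary}

\subsubsection{Coupled standard maps}\label{sssec_example}

Let $U$ be a Morse function on $\R^n/2\pi\Z^n$ and consider
\[
\varphi(x,y)=(x+Y,Y),\qquad Y=y-\nabla U(x).
\]
It is generated by $\alpha(t)U(x)+\frac12\beta(t)|y|^2$, for suitable bump functions $\alpha,\beta$ with disjoint supports. The contractible fixed points are the $(x,0)$ with $x\in\crit U$, and their indices are $\sign\det D^2U(x)$. An eigenvalue $\mu\in(0,4)$ of $D^2U(x)$ gives multipliers $e^{\pm\sqrt{-1}\,\theta}$ of signature $\pm1$, where $0<\theta<\pi$ and $2\cos\theta=2-\mu$. Put $w(\mu)=\sqrt{\mu(4-\mu)}$ on $(0,4)$ and $w=0$ elsewhere. Then
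\[
\K_1(\varphi)=\sum_{x\in\crit U}\sign\det D^2U(x)\ \tr w(D^2U(x)).
\]
For the Froeschl\'e potential $U=-a\cos x_1-b\cos x_2-c\cos(x_1+x_2)$, with $0<a,b<2$, this equals $2c\,(w'(a)+w'(b))+O(c^2)$. Hence for small $c\neq0$ every large odd integer is a virtual period.

\subsubsection{What remains open}\label{sssec_open}

Theorem~\ref{main1} {\bf does not} cover maps with all $s_\lambda=0$. These include maps whose fixed points are all hyperbolic, and products of Hamiltonian diffeomorphisms of tori. On $\R^{2n}$ some hypothesis is necessary, as linear maps show. On tori we do not know whether it is. Our argument also stops at even $k$: a doubly covered orbit may reverse the orientation of its negative space, and it then appears in the faithful components exactly as a simple orbit does. Finally, other closed symplectic manifolds would require an equivariant torsion in Floer theory, which we do not construct.

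\section{Torsion with symmetries}\label{sec_torsion}

In this section we show that an invariant function without free critical points satisfies a system of linear relations among the weights at its fixed critical points. Throughout, $G$ is a cyclic group of odd order $k\geq3$ with generator $\tau$. We write $\zeta=e^{2\pi\sqrt{-1}/k}$ and $U_k=(\Z/k\Z)^\times$. The faithful characters of $G$ are $\chi_a(\tau)=\zeta^a$, $a\in U_k$. A point is {\it free} if its isotropy group is trivial. Euler characteristics are denoted by $\eu$.

\subsection{Definition and basic properties}

A {\it $G$-complex} is a finite complex of convex cells which $G$ permutes by affine maps, in such a way that an element preserving a cell fixes it pointwise. For a pair $(X,A)$ of $G$-complexes give the cellular chains $C_*(X,A;\C)$ the Hermitian product for which the cells are orthonormal. Let $\chi$ be a faithful character, $C^\chi_*$ the $\chi$-isotypical subcomplex, and $\Delta^\chi_q=\partial\partial^*+\partial^*\partial$ its Laplacian in degree $q$. The pair is called {\it acyclic} if $C_*^\chi$ is acyclic. In this case we set
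\[
t_\chi(X,A)=\frac12\sum_q(-1)^q\,q\,\log\det\Delta_q^\chi .
\]

\begin{lemma}\label{lemma_properties}
The following hold.
\begin{itemize}
\item[(a)] Let $B\subset A\subset X$. If two of $(X,B)$, $(X,A)$, $(A,B)$ are acyclic then so is the third, and $t_\chi(X,B)=t_\chi(X,A)+t_\chi(A,B)$.
\item[(b)] $t_\chi$ is invariant under equivariant subdivision.
\item[(c)] Let $L\subset G$ be a non-trivial subgroup and $(X,A)$ an acyclic pair of $L$-complexes. Then $G\times_L(X,A)$ is acyclic, with torsion $t_{\chi|_L}(X,A)$.
\item[(d)] Assume that $G$ acts trivially on the homology of $(X,A)$ and of $(X',A')$. Then these pairs and their product are acyclic, and
\[
t_\chi((X,A)\times(X',A'))=\eu(X',A')\,t_\chi(X,A)+\eu(X,A)\,t_\chi(X',A').
\]
\end{itemize}
\end{lemma}

\begin{proof}
An orbit of cells with non-trivial stabilizer does not contribute to $C^\chi$, since $\chi$ is faithful. A free orbit contributes one unit vector. Up to a universal sign, $t_\chi$ is the logarithm of the modulus of the Reidemeister torsion of $C^\chi$ in this basis~\cite[\S1]{RS}. Thus (a) is the multiplicativity of torsion in short exact sequences~\cite[Theorem~3.1]{Mi}.

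For (b), filter the subdivided complex by the skeleta of the original one. Cells with non-trivial stabilizer are subdivided into cells of the same kind, and contribute nothing. A free orbit of cells contributes the relative chain complex of one subdivided cell. This is the complexification of a based complex over $\Z$ with homology $\Z$, so its torsion is $\pm1$. Now apply~\cite[Theorem~5.2]{Mi}.

For (c), restricting chains to $(X,A)$ identifies the two isotypical complexes, isometrically up to a constant factor.

In (d) acyclicity is clear because $\chi\neq1$. For $g\in G$ and $s>0$ put
\[
\Theta_g(s)=\sum_q(-1)^q\,q\,\tr(g\,e^{-s\Delta_q}),
\]
where $\Delta_q$ is the Laplacian on all chains. The same sum without the factor $q$ is the Lefschetz number of $g$, which here is the Euler characteristic. The Laplacian of the product is $\Delta\otimes1+1\otimes\Delta'$, so its function $\Theta_g$ equals $\eu(X',A')\Theta_g+\eu(X,A)\Theta'_g$. Averaging against $\bar\chi(g)$ gives the same identity for the functions
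\[
\sum_q(-1)^q\,q\,\tr e^{-s\Delta^\chi_q}=\sum_{\mu>0}n_\mu e^{-s\mu}.
\]
Such a function determines the integers $n_\mu$, and $t_\chi=\frac12\sum n_\mu\log\mu$.
\end{proof}

We pass to manifolds by means of the following result.

\begin{theorem}[Illman~\cite{Il}]\label{thm_illman}
A compact smooth manifold with a smooth action of a finite group has a smooth equivariant triangulation, which may be prescribed on the boundary. Any two have equivariantly isomorphic subdivisions.
\end{theorem}

After a barycentric subdivision such a triangulation is a $G$-complex. By Lemma~\ref{lemma_properties}(b), the numbers $t_\chi(Y)$ and $t_\chi(Y,\partial Y)$ are invariants of a compact smooth $G$-manifold $Y$ whenever they are defined.

\subsection{Calculation for a representation}

Let $W$ be an orthogonal representation of $G$, with unit disc $D(W)$ and unit sphere $S(W)$. Since $k$ is odd, $G$ acts trivially on the homology of $D(W)$, of $S(W)$ and of the pair. Set $t_\chi(W)=t_\chi(D(W),S(W))$. Let $m_j(W)$ be the multiplicity of $\zeta^j$ as an eigenvalue of $\tau$ on $W\otimes\C$. Note that $m_j=m_{-j}$ and $\dim W\equiv m_0 \pmod 2$. For $a,j\in U_k$ the quotient $a/j$ is taken in $U_k$.

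\begin{lemma}\label{lemma_rep}
We have $t_\chi(S(W))=-t_\chi(W)$ and
\[
t_{\chi_a}(W)=\frac{(-1)^{\dim W}}{2}\sum_{j\in U_k}m_j(W)\log|1-\zeta^{a/j}| .
\]
\end{lemma}

\begin{proof}
Split $W$ into trivial lines and planes. In a plane where $\tau$ rotates by $2\pi j/k$ take a regular $k$-gon $\Pi_j$, cut into $k$ triangles from its center. If $j\notin U_k$ then no cell is free, and all torsions vanish. If $j\in U_k$ then $\tau^{1/j}$ takes each triangle to the next. The $\chi_a$-component for $(\Pi_j,\partial\Pi_j)$ is then one-dimensional in degrees $1$ and $2$, with a differential of modulus $|1-\zeta^{a/j}|$. The component for $\partial\Pi_j$ is the same, in degrees $0$ and $1$. Hence
\[
t_{\chi_a}(\Pi_j,\partial\Pi_j)=\log|1-\zeta^{a/j}|=-t_{\chi_a}(\partial\Pi_j),\qquad t_{\chi_a}(\Pi_j)=0 .
\]

Let $\Pi$ be the product of these polygons and of intervals in the trivial lines. By Lemma~\ref{lemma_properties}(d), $t_{\chi_a}(\Pi)=0$ and $t_{\chi_a}(\Pi,\partial\Pi)$ is given by the stated formula; the factor $\frac12$ appears because each plane is counted in both $m_j$ and $m_{-j}$. Scale $\Pi$ into the interior of $D(W)$. Then $\Pi$ and the radial collar $\partial\Pi\times[0,1]$ form a smooth cell decomposition of $D(W)$. By (d) the collar has zero torsion relative to either end. So $t_\chi(W)=t_\chi(\Pi,\partial\Pi)$, and $t_\chi(S(W))=t_\chi(\partial\Pi)=-t_\chi(W)$ by (a).
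\end{proof}

\subsection{Level sets of invariant Morse functions}

We use two facts from~\cite{Wa}. For a finite group, invariant Morse functions are $C^2$-dense among invariant functions. Near a non-degenerate critical point $p$ of an invariant function $f$ there are coordinates, linear for the isotropy group $G_p$, in which $f=f(p)-|w^-|^2+|w^+|^2$. Here $w^\pm$ belongs to the positive, respectively negative, space $W_p^\pm$ of the Hessian.

\begin{proposition}\label{prop_jump}
Let $f$ be an invariant function on a closed $G$-manifold of even dimension. Let $c_0<c_1$ be regular values such that all critical points in $f^{-1}([c_0,c_1])$ are non-degenerate and none is free. If $f^{-1}(c_0)$ is acyclic then so is $f^{-1}(c_1)$, and
\[
t_\chi(f^{-1}(c_1))-t_\chi(f^{-1}(c_0))=\sum_{Gp}\Big(t_{\chi|_{G_p}}(W_p^-)-t_{\chi|_{G_p}}(W_p^+)\Big).
\]
The sum is over the orbits of critical points in $f^{-1}([c_0,c_1])$.
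\end{proposition}

\begin{proof}
The flow of an invariant gradient identifies levels that are not separated by a critical value. It therefore suffices to compare levels $\Sigma_-$ and $\Sigma_+$ just below and just above a critical value. Take an invariant metric which is Euclidean in the Morse coordinates. Its gradient flow identifies the complements of the interiors of
\[
\bigsqcup_{Gp}G\times_{G_p}\big(S(W^-_p)\times D(W_p^+)\big)\subset\Sigma_-,\qquad
\bigsqcup_{Gp}G\times_{G_p}\big(D(W^-_p)\times S(W_p^+)\big)\subset\Sigma_+ .
\]
Call this common complement $Y$. By Theorem~\ref{thm_illman} we can triangulate $\Sigma_\pm$ so that $Y$ is a subcomplex.

Put $\epsilon_p=(-1)^{\dim W_p^-}=(-1)^{\dim W_p^+}$, and write $t_p^\pm=t_{\chi|_{G_p}}(W_p^\pm)$. Both discs have relative Euler characteristic $\epsilon_p$, and both spheres have Euler characteristic $1-\epsilon_p$. Since $G_p\neq1$, Lemmas~\ref{lemma_properties} and~\ref{lemma_rep} show that $(\Sigma_\pm,Y)$ are acyclic, with
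\[
t_\chi(\Sigma_+,Y)=\sum_{Gp}\big((1-\epsilon_p)t_p^--\epsilon_pt_p^+\big),\qquad
t_\chi(\Sigma_-,Y)=\sum_{Gp}\big((1-\epsilon_p)t_p^+-\epsilon_pt_p^-\big).
\]
If $\Sigma_-$ is acyclic then so are $Y$ and $\Sigma_+$. Subtracting the two formulas and using Lemma~\ref{lemma_properties}(a) gives the result.
\end{proof}

\subsection{Functions which are quadratic at infinity}\label{ssec_quadratic}

Let $\T$ be a torus, possibly a point, with the trivial action. Let $E$ be an orthogonal representation of $G$ with $\dim(\T\times E)$ even, and $q$ an invariant non-degenerate quadratic form on $E$ with positive and negative spaces $E^\pm$. We consider invariant functions
\begin{equation}\label{quadratic_at_infinity}
f(\theta,\xi)=q(\xi)+b(\theta,\xi)\quad\text{on }\T\times E,\qquad\text{with }\nabla b\text{ bounded}.
\end{equation}
Their critical sets are compact. Recall that a Dirichlet character $\eta:U_k\to\C^\times$ is {\it primitive} if it does not factor through $U_m$ for any divisor $m<k$ of $k$.

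\begin{proposition}\label{prop_relations}
Let $f$ be a Morse function of the form~\eqref{quadratic_at_infinity}.
\begin{itemize}
\item[(i)] The sum of $(-1)^{\ind p}$ over the free critical points vanishes.
\item[(ii)] If there are no free critical points then, for every primitive $\eta$,
\[
\sum_{\substack{p\in\crit f\\ G_p=G}}(-1)^{\ind p}\sum_{j\in U_k}\eta(j)\,m_j(W_p^-)
=\eu(\T)\,(-1)^{\dim E^-}\sum_{j\in U_k}\eta(j)\,m_j(E^-).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Choose the invariant norm so that $q=|\xi^+|^2-|\xi^-|^2$. Let $\beta$ be a cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The gradient of $\beta(|\xi|/r)b$ is bounded independently of $r\geq1$, whereas $|\nabla q|=2|\xi|$. For large $r$, replacing $b$ by $\beta(|\xi|/r)b$ therefore changes nothing near the critical points and creates no new ones. We make this replacement. Let $h$ be a Morse function on $\T$, and put $f_0=q+\beta(|\xi|/r)h$. For large $r$ its critical points are the $(\theta,0)$ with $\theta\in\crit h$. They are all fixed by $G$, and $f=f_0=q$ for $|\xi|\geq2r$. \\

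\noindent {\it Step 1. Signed counts.} Let $L\subset G$ be a subgroup. The restrictions of $f$ and $f_0$ to the fixed set of $L$ agree outside a compact set, so they have the same signed number of critical points. Restriction does not change the parity of a Morse index, because $k$ is odd. Hence
\begin{equation}\label{signed_count}
\sum_{p\in\crit f,\ G_p\supset L}(-1)^{\ind p}=\eu(\T)\,(-1)^{\dim E^-}.
\end{equation}
The right hand side does not depend on $L$. By downward induction, the critical points whose isotropy group is a given proper subgroup have signed count zero. This proves (i). \\

\noindent {\it Step 2. Comparing torsions.} Assume from now on that $f$ has no free critical points. Take $\rho>2r$ such that $|f|,|f_0|<\rho^2/2$ for $|\xi|\leq2r$. Pull both functions back to the closed manifold
\[
\T\times\{(\xi,s)\in E\times\R: |\xi|^2+s^2=\rho^2\}
\]
by forgetting $s$. On $s=0$ the only critical values are $\pm\rho^2$. The critical points between the levels $\pm\rho^2/2$ thus form two copies of those on $\T\times E$, one in each hemisphere. These two levels are regular and are the same for $f$ and $f_0$. The lower one is equivariantly diffeomorphic to $\T\times S(E^-)\times S(E^+\oplus\R)$, so it is acyclic. By Proposition~\ref{prop_jump}, for each $a\in U_k$ the sum
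\begin{equation}\label{sum_jumps}
\sum_{Gp}\Big(t_{\chi_a|_{G_p}}(W_p^-)-t_{\chi_a|_{G_p}}(W_p^+)\Big)
\end{equation}
over the critical orbits in $\T\times E$ is the same for $f$ and for $f_0$.

If $G_p=G$ then $m_j(W_p^+)=m_j(E)-m_j(W_p^-)$ for $j\in U_k$. By Lemma~\ref{lemma_rep}, the term of $p$ in~\eqref{sum_jumps} is
\[
(-1)^{\ind p}\sum_{j\in U_k}\Big(m_j(W_p^-)-\tfrac12m_j(E)\Big)\log|1-\zeta^{a/j}| .
\]
The parts involving $m_j(E)$ add up to the same total for $f$ and $f_0$, by~\eqref{signed_count} with $L=G$. If $G_p$ has order $m<k$ then $\chi_a|_{G_p}$ depends only on $a$ modulo $m$, and so does the term of $p$. Set
\[
D_j=\sum_{p\in\crit f,\ G_p=G}(-1)^{\ind p}m_j(W_p^-)-\eu(\T)(-1)^{\dim E^-}m_j(E^-).
\]
We have shown that there are functions $u_m:U_m\to\R$ such that
\begin{equation}\label{torsion_identity}
\sum_{j\in U_k}D_j\log|1-\zeta^{a/j}|=\sum_{m\mid k,\ 1<m<k}u_m(a\bmod m)\qquad\text{for all }a\in U_k .
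\end{equation}

\noindent {\it Step 3. Removing the intermediate strata.} We must show that $\sum_j\eta(j)D_j=0$. If $\eta(-1)=-1$ this follows from $D_j=D_{-j}$. If $\eta(-1)=1$, multiply~\eqref{torsion_identity} by $\eta(a)$ and sum over $a$. The right hand side gives zero, because $\eta$ is non-trivial on the kernel of each map $U_k\to U_m$. We get
\[
\Big(\sum_{j\in U_k}\eta(j)D_j\Big)\Big(\sum_{c\in U_k}\eta(c)\log|1-\zeta^c|\Big)=0 .
\]
For $\eta$ even and primitive, the second factor equals $-\mathfrak g(\eta)L(1,\bar\eta)$, where $\mathfrak g(\eta)$ is the Gauss sum, of modulus $\sqrt k$; see~\cite[Theorem~4.9]{Was}. By Dirichlet's theorem $L(1,\bar\eta)\neq0$. This concludes the proof.
\end{proof}

To treat degenerate functions we need to know when a perturbation can create free critical points. The next lemma is a variational form of an observation from~\cite{CMY}.

\begin{lemma}\label{lemma_no_free}
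Let $f$ be of the form~\eqref{quadratic_at_infinity}. Assume that there is no critical point $p$ at which $G_p$ acts effectively on $\ker D^2f(p)$. Then invariant functions that are sufficiently $C^2$-close to $f$ have no free critical points.
\end{lemma}

\begin{proof}
Otherwise there are invariant functions $f_\nu\to f$ with free critical points $p_\nu$, which we may assume to converge to some $p\in\crit f$. Choose $g\neq1$ in $G_p$ acting trivially on $\ker D^2f(p)$. Work in flat coordinates centered at $p$, where $g$ is an orthogonal map. The vector $w_\nu=gp_\nu-p_\nu$ is non-zero and orthogonal to the fixed space of $g$, hence to $\ker D^2f(p)$. Both $p_\nu$ and $gp_\nu$ are critical for $f_\nu$, so $D^2f(p)w_\nu=o(|w_\nu|)$. A limit of $w_\nu/|w_\nu|$ is then a unit vector lying both in the kernel and in its orthogonal complement, which is absurd.
\end{proof}

\section{The discrete action functional}\label{sec_action}

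Here we put the periodic problem in the form of Section~\ref{ssec_quadratic}, and express the numbers appearing in Proposition~\ref{prop_relations} in terms of $\varphi$. The material goes back to Chaperon~\cite{Ch} and Bott~\cite{Bo}; see also~\cite{HHM,Lo}. We give proofs in the form needed.

\subsection{Generating functions}

Let $\tilde\varphi^t$ be the flow of $H$. For $N\geq2$ put
\[
\psi_i=\tilde\varphi^{i/N}\circ(\tilde\varphi^{(i-1)/N})^{-1},
\]
and let $\psi_i^0$ be the linear maps obtained in the same way from $Q$. Both sequences are $N$-periodic in $i$. A function $S$ {\it generates} a map $(x,y)\mapsto(X,Y)$ if the graph of the map is given by
\[
X-x=\nabla_2S(x,Y),\qquad y-Y=\nabla_1S(x,Y).
\]

\begin{lemma}\label{lemma_gen}
For large $N$, the maps $\psi_i$ and $\psi_i^0$ are generated by $N$-periodic sequences of functions $S_i$ and $S_i^0$ whose Hessians have norm less than $\frac12$. Each $S_i$ is $\Gamma$-invariant, each $S^0_i$ is a $V$-invariant quadratic form, and $\nabla S_i-\nabla S^0_i$ is bounded.
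\end{lemma}

\begin{proof}
The Hessian of $H$ is bounded. So the flow maps $\psi$ over time intervals of length at most $1/N$ have $d\psi-I$ uniformly small. Then $T(x,y)=(x,Y)$ is a diffeomorphism of $\R^{2n}$, and the closed form $(y-Y)dx+(X-x)dY$ has a primitive $S(x,Y)$ with small Hessian. Since $\psi$ commutes with translations by $\Gamma$, the gradient of $S$ is $\Gamma$-invariant. With a suitable choice of additive constants, $S$ solves $\partial_tS=H_t(x+\nabla_2S,Y)$ and vanishes at the initial time. Hence $S$ itself is $\Gamma$-invariant. The same argument applies to $Q$ and $V$, giving $\psi^0$, $T^0$ and $S^0$. Finally, $\psi-\psi^0$ is bounded by Gronwall's inequality, because $\nabla R$ is bounded. It follows that $T^{-1}-(T^0)^{-1}$ is bounded, and then so is $\nabla S-\nabla S^0$.
\end{proof}

Fix such an $N$. For $k\geq1$ and $z_i=(x_i,y_i)$, $i\in\Z/kN\Z$, the discrete action functional is
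\[
\A_k(z)=\sum_{i=1}^{kN}\big(x_i\cdot(y_{i+1}-y_i)+S_i(x_i,y_{i+1})\big).
\]
It is defined on the quotient of $(\R^{2n})^{kN}$ by the diagonal action of $\Gamma$. It is invariant under the group $G=\Z_k$ generated by $(\tau z)_i=z_{i+N}$. The fixed set of $G$ is the domain of $\A_1$, and there $\A_k=k\A_1$. We have
\begin{equation}\label{gradient}
\begin{aligned}
\nabla_{x_i}\A_k&=y_{i+1}-y_i+\nabla_1S_i(x_i,y_{i+1}),\\
\nabla_{y_{i+1}}\A_k&=x_i-x_{i+1}+\nabla_2S_i(x_i,y_{i+1}).
\end{aligned}
\end{equation}
These vanish exactly when $z_{i+1}=\psi_i(z_i)$. So $z\mapsto z_1$ is a bijection from $\crit\A_k$ to the set of contractible fixed points of $\varphi^k$. Linearizing~\eqref{gradient} identifies $\ker D^2\A_k(z)$ with $\ker(d\varphi^k(z_1)-I)$. If $z_1$ has minimal period $d$ then $G_z$ is generated by $\tau^d$, which acts on this kernel as $d\varphi^d(z_1)$.

\begin{lemma}\label{lemma_form}
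Let $k$ be admissible. Then $\A_k$ is of the form~\eqref{quadratic_at_infinity}, with $\T=V/\Gamma$ and $q$ the discrete action functional of $Q$. If $G_z$ acts effectively on $\ker D^2\A_k(z)$ for some critical point $z$, then $k$ is a virtual period.
\end{lemma}

\begin{proof}
Let $E$ be the orthogonal complement of the diagonal copy of $V$ in $(\R^{2n})^{kN}$. The functional $q$ built from the $S_i^0$ is a $V$-invariant quadratic form with kernel isomorphic to $\ker(P^k-I)=V$. So it is non-degenerate on $E$. By Lemma~\ref{lemma_gen}, $\A_k-q$ has bounded gradient. For the last claim, an effective linear action of a finite group has a vector with trivial stabilizer. The corresponding tangent vector at $z_1$ has minimal period $k$.
\end{proof}

\begin{lemma}\label{lemma_degree}
There is a sign $\varepsilon$, depending only on $n$ and $N$, such that the local degree of $\nabla\A_1$ at an isolated critical point $z$ equals $\varepsilon\,i(\varphi,z_1)$.
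\end{lemma}

\begin{proof}
Regard the two expressions in~\eqref{gradient} as a function of $(z_i,z_{i+1})$. It vanishes when $z_{i+1}=\psi_i(z_i)$, and its derivative in $z_{i+1}$ is within distance $\frac12$ of the orthogonal matrix $J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. So it equals $J_i(z)(z_{i+1}-\psi_i(z_i))$, where $J_i$ is continuous and $\|J_i-J\|\leq\frac12$. Deforming each $J_i$ linearly to $J$ shows that, up to a universal sign, the degree is that of $z\mapsto(z_{i+1}-\psi_i(z_i))_i$.

Now take $z_1$ and $w_i=z_{i+1}-\psi_i(z_i)$, $i<N$, as coordinates. This change of variables has Jacobian $1$. In the last component replace $w$ by $sw$, with $s$ going from $1$ to $0$. The zeros do not move, and we end with the map $(z_1,w)\mapsto(w,z_1-\tilde\varphi(z_1))$.
\end{proof}

\subsection{Isotypical components of the Hessian}

Let $B_1,\dots,B_N$ be real symmetric matrices of norm less than $\frac12$. Their quadratic forms $\frac12u\cdot B_iu$ generate linear symplectic maps $A_i$; put $A=A_N\cdots A_1$. For $\omega\in S^1$ define a Hermitian form on $(\C^{2n})^N$, with $u_i=(x_i,y_i)$ and $y_{N+1}:=\omega y_1$, by
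\[
h_\omega(u)=\sum_{i=1}^N\Big(2\re\langle x_i,y_{i+1}-y_i\rangle+\big\langle(x_i,y_{i+1}),B_i(x_i,y_{i+1})\big\rangle\Big).
\]
The {\it Bott function} $\Lambda(\omega)$ is the Morse index of $h_\omega$. We write $\Lambda_x$ when the $B_i$ are the Hessians of the $S_i$ along a contractible fixed point $x$, so that $A=d\varphi(x)$. We write $\Lambda_P$ when they are the Hessians of the $S_i^0$.

The $\omega$-eigenspace of $\tau$ on $(\C^{2n})^{kN}$ consists of the sequences with $u_{i+N}=\omega u_i$. At the critical point $x^k$ given by the $k$-th iterate of $x$, the Hessian of $\A_k$ restricts to $kh_\omega$ on this eigenspace. Hence
\begin{equation}\label{bott_formula}
m_j(W^-_{x^k})=\Lambda_x(\zeta^j),\qquad\text{and likewise}\qquad m_j(E^-)=\Lambda_P(\zeta^j).
\end{equation}

\begin{lemma}\label{lemma_bott}
The form $h_\omega$ is degenerate if and only if $\omega$ is an eigenvalue of $A$. The function $\Lambda$ is locally constant away from the eigenvalues, and its counterclockwise jump across $\lambda\in S^1$ is $\sigma_\lambda(A)$.
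\end{lemma}

\begin{proof}
As in~\eqref{gradient}, $u\in\ker h_\omega$ if and only if $u_{i+1}=A_iu_i$ for $1\leq i\leq N$, where $u_{N+1}=\omega u_1$. This gives the first claim and local constancy.

Write $\omega=e^{\sqrt{-1}\,\theta}$. Only $y_{N+1}$ depends on $\theta$, so for $u\in\ker h_\omega$ we have
\[
\frac{\partial h_\omega}{\partial\theta}(u)=2\re\langle x_{N+1},\sqrt{-1}\,y_{N+1}\rangle=-\kappa(u_1).
\]
If $\lambda$ is a simple eigenvalue then $\kappa(u_1)\neq0$, and the index jumps by $\sign\kappa(u_1)=\sigma_\lambda(A)$.

In general, choose a small disc around $\lambda$ which is invariant under $\mu\mapsto1/\bar\mu$ and contains no other eigenvalue. The map $B_N\mapsto A$ is open, so a small change of $B_N$ makes the spectrum of $A$ simple. This does not change $\Lambda$ at the two points where the boundary of the disc meets $S^1$. Nor does it change the signature of $\kappa$ on the sum of the generalized eigenspaces belonging to the disc. That sum splits $\kappa$-orthogonally into eigenlines for eigenvalues on $S^1$, and planes of signature zero for pairs $\mu,1/\bar\mu$ off $S^1$. The general case thus follows from the simple one.
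\end{proof}

\section{Proofs of the main results}\label{sec_proofs}

\subsection{Proof of the Period Theorem}

Since $|\K_l|\leq v$, inequality~\eqref{threshold} forces $k\geq3$. Suppose that $k$ is not a virtual period. Then no primitive $k$-th root of unity is an eigenvalue of $d\varphi(x)$ for $x\in\fix_0(\varphi)$. The same holds for $P$, by admissibility.

Let $f$ be an invariant Morse function obtained from $\A_k$ by a $C^2$-small perturbation supported near the compact set $\crit\A_k$. By Lemmas~\ref{lemma_form} and~\ref{lemma_no_free} it has no free critical points, so Proposition~\ref{prop_relations}(ii) applies. We now identify the two sides of that identity.

Each critical point $p$ of $f$ with $G_p=G$ lies near $x^k$ for a unique $x\in\fix_0(\varphi)$. For $j\in U_k$ the Hessian at $x^k$ is non-degenerate on the $\zeta^j$-eigenspace, by Lemma~\ref{lemma_bott}. Hence~\eqref{bott_formula} gives
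\[
m_j(W_p^-)=\Lambda_x(\zeta^j).
\]
The index of $p$ has the same parity as its index for the restriction of $f$ to the fixed set of $G$. That restriction is a small perturbation of $k\A_1$. By Lemma~\ref{lemma_degree}, the signs $(-1)^{\ind p}$ of the points $p$ near $x^k$ add up to $\varepsilon\,i(\varphi,x)$.

If $\Gamma\neq0$ then $\eu(\T)=0=i_\infty$. If $\Gamma=0$ then $\eu(\T)=1$, and Lemma~\ref{lemma_degree} applied to $Q$ gives $(-1)^{\dim E^-}=(-1)^{\Lambda_P(1)}=\varepsilon\,i_\infty$. In both cases the identity reads
\[
\sum_{j\in U_k}\eta(j)F(\zeta^j)=0\quad\text{for all primitive }\eta,\qquad\text{where}\quad F=\sum_{x}i(\varphi,x)\Lambda_x-i_\infty\Lambda_P .
\]
Redefine $F$ at the eigenvalues so that it is continuous from the right. This does not affect its values at primitive $k$-th roots of unity. By Lemma~\ref{lemma_bott} the jumps of $F$ are the numbers $s_\lambda(\varphi)$, and $\sum|s_\lambda|\leq v$. Lemma~\ref{lemma_sums} below and Remark~\ref{rmk_some_l} now contradict~\eqref{threshold}. So $k$ is a virtual period.

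If the contractible fixed points of $\varphi^k$ are non-degenerate, then $\A_k$ is Morse and the periodic tangent vector just found is zero. Thus $\A_k$ has a free critical point. By Proposition~\ref{prop_relations}(i) it has free critical points of both parities of the index. These belong to different orbits of $\varphi$. The proof of Theorem~\ref{main1} is complete. \qed

\subsection{Proof of Theorem~\ref{main2}}

We consider the two cases separately. \\

\noindent {\it Case (i).} By Remark~\ref{rmk_some_l} we have $\K_l(\varphi^m)\neq0$ for some $l$. By Theorem~\ref{main1}, every large $k$ coprime to $2l$ is the minimal period of a contractible periodic point of $\varphi^m$. The minimal period of this point under $\varphi$ is $kd$ for some divisor $d$ of $m$. Each such period arises from at most $m$ values of $k$, and is at most $mk$. So these periods have positive lower density. \\

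\noindent {\it Case (ii).} Here $Q=0$, and $q$ changes sign under $x\mapsto-x$. Hence it has index $n(kN-1)$ on $E$. The top homology class of the torus gives a critical point $z$ of $\A_k$ of Morse index
\[
n(kN-1)+2n=n(kN+1),
\]
as in~\cite{CZ1,Ch}. Let $d$ be the minimal period of $z_1$, and put $m=k/d$. View $z_1$ as a fixed point of $\varphi^d$, with $dN$ steps in place of $N$. Its Bott function is constant, by hyperbolicity and Lemma~\ref{lemma_bott}. By~\eqref{bott_formula}, whose derivation does not use the parity of the iteration, the index of $z$ is a multiple of $m$. As $m$ also divides $k$, it divides $n$. So every $k$ coprime to $n$ is a minimal period. \\

Finally, assume that $\varphi$ has simple Floquet spectrum and that (ii) fails. Let $m$ be the least period of a contractible orbit with a multiplier $\lambda\in S^1$. The fixed points of $\varphi^m$ of smaller period are hyperbolic. So only the $m$ points of this orbit contribute to $s_\lambda(\varphi^m)$. They have the same index $\pm1$ and the same signature $\pm1$. Hence $s_\lambda(\varphi^m)=\pm m$, and (i) holds. \qed

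\subsection{Proof of Corollary~\ref{cor_even}}

The map $\tilde\varphi$ is odd. So $z\mapsto-z$ permutes $\fix_0(\varphi)$, preserving indices and linearizations. The pairs of distinct points that it exchanges contribute an even number to $s_\lambda(\varphi)$. Its fixed points on $M$ are the $p\in\frac12\Gamma/\Gamma$. Each $H_t$ is even about such a point, so $p\in\fix_0(\varphi)$, and $i(\varphi,p)$ is odd by Borsuk's theorem. The signature $\sigma_\lambda$ has the same parity as the algebraic multiplicity of $\lambda$. By hypothesis, then, $s_\lambda(\varphi)$ is odd. Now apply Remark~\ref{rmk_some_l} and Theorem~\ref{main1}. \qed

\appendix

\section{Step functions and primitive characters}\label{app_sums}

We show that a step function can be orthogonal to all primitive characters modulo $k$ only if its Fourier coefficients at frequencies coprime to $k$ are small.

\begin{lemma}\label{lemma_sums}
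Let $F:S^1\to\R$ be a right-continuous step function with jumps $s_\lambda$, where $\sum|s_\lambda|\leq v$. Let $k\geq3$ be odd, and let $l\geq1$ be coprime to $k$. If $\sum_{j\in U_k}\eta(j)F(\zeta^j)=0$ for every primitive character $\eta$ modulo $k$, then
\[
\Big|\sum_\lambda s_\lambda\lambda^{-l}\Big|\leq4\pi l^2v\ \frac{\delta(k)^3(1+\log k)}{k}.
\]
\end{lemma}

\begin{proof}
We may assume $l<k/2$, since otherwise the right hand side is at least $v$. For integers $|r|<k/2$ put
\[
c_r=\frac1k\sum_{j\bmod k}F(\zeta^j)\zeta^{-jr},\qquad\text{so that}\qquad F(\zeta^j)=\sum_rc_r\zeta^{jr}.
\]
Summation by parts gives
\[
k(1-\zeta^{-r})c_r=\sum_{j\bmod k}\big(F(\zeta^j)-F(\zeta^{j-1})\big)\zeta^{-jr}.
\]
The difference on the right is the sum of the $s_\lambda$ over the arc $(\zeta^{j-1},\zeta^j]$. On this arc $|\zeta^{-jl}-\lambda^{-l}|\leq2\pi l/k$. Using $4|r|\leq k|1-\zeta^{-r}|\leq2\pi|r|$ we obtain
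\begin{equation}\label{fourier_bounds}
|c_r|\leq\frac v{4|r|}\quad(r\neq0),\qquad\quad\Big|\sum_\lambda s_\lambda\lambda^{-l}\Big|\leq2\pi l\Big(|c_l|+\frac vk\Big).
\end{equation}

Extend characters by zero to the integers not coprime to $k$. For primitive $\eta$ and every $r$ we have $\sum_j\eta(j)\zeta^{jr}=\bar\eta(r)\mathfrak g(\eta)$, with $\mathfrak g(\eta)\neq0$; see~\cite[Chapter~4]{Was}. So the hypothesis says that $\sum_rc_r\bar\eta(r)=0$. Multiply by $\eta(l)$ and sum over all primitive $\eta$. By orthogonality of characters and M\"obius inversion, for $r$ coprime to $k$,
\[
\sum_{\eta\text{ primitive}}\eta(l)\bar\eta(r)=\sum_{d\,\mid\,\gcd(k,r-l)}\mu(k/d)\,|U_d| .
\]
For $r=l$ this is the number $k^*$ of primitive characters. Therefore
\[
k^*|c_l|\leq\frac v4\sum_{d\mid k}d\sum_{\substack{r\equiv l\ (\mathrm{mod}\ d)\\ r\neq0,l}}\frac1{|r|}.
\]
In the inner sum write $r=l+ds$, with $0<|s|\leq k$. Then $d|s|\leq|r|+l\leq2l|r|$. So the inner sum is at most $4l(1+\log k)/d$, and
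\[
k^*|c_l|\leq v\,l\,\delta(k)(1+\log k).
\]

The function $k^*$ is multiplicative. It equals $p-2$ at a prime $p$, and $p^{e-2}(p-1)^2$ at $p^e$ for $e\geq2$. For odd $p$ it is thus at least $p^e/3$ at every power $p^e$. If $k$ has $\nu$ distinct prime factors then $\delta(k)\geq2^\nu$, so $k^*\geq k/3^\nu\geq k/\delta(k)^2$. Hence
\[
|c_l|\leq v\,l\ \frac{\delta(k)^3(1+\log k)}k .
\]
Inserting this in~\eqref{fourier_bounds} proves the lemma.
\end{proof}

\end{document}
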